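\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}[1]{\left\langle #1\right\rangle}

\title{Commuting toral endomorphisms --- an effective Berend theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berend determined the commutative semigroups of endomorphisms of a torus for which every infinite invariant set is dense. A rate of density was known on the circle, and for groups of automorphisms of maximal rank. We prove that the same triple logarithmic rate holds for all of Berend's semigroups. It is deduced from an equidistribution theorem for measures which have positive entropy at a single scale.
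\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a commutative semigroup of non-singular integer $d\times d$ matrices, acting on the torus $\T^d=\R^d/\Z^d$. Furstenberg \cite{F} proved that when $d=1$ and $\Sigma$ contains two multiplicatively independent integers, every infinite $\Sigma$-invariant set is dense. Berend \cite{B} showed in 1983 that in arbitrary dimension this property is equivalent to the following three conditions:
\begin{enumerate}
\item[(B1)] for some $g\in\Sigma$, the characteristic polynomial of $g^n$ is irreducible over $\Q$ for all $n\ge1$;
\item[(B2)] every common eigenvector of $\Sigma$ has an eigenvalue of modulus greater than one for some element of $\Sigma$;
\item[(B3)] $\Sigma$ contains two multiplicatively independent elements.
\end{enumerate}
Neither proof tells how fast an orbit becomes dense, and it is this question that concerns us here. We write $\|\cdot\|$ for the maximum norm on $\R^d$ and for its operator norm, and $\dist{x}$ for the distance from $x$ to $\Z^d$. We put
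$$
\Sigma(N):=\{\sigma\in\Sigma:\ \|\sigma\|\le N\}.
$$
A set is $\ve$-dense if every point of $\T^d$ lies within distance $\ve$ of one of its points. All logarithms are to base $2$.

On the circle the question was answered by Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}, who proved that $\Sigma(N)x$ is $(\log\log\log N)^{-c}$-dense for Diophantine $x$. Gayfulin and Moshchevitin \cite{GM} simplified the argument for two coprime multipliers and obtained every exponent $c<1/8$. Kravitz and Leng \cite{KL} adapted the method to an action arising in the pyjama problem. In higher dimensions, Z.~Wang \cite{W} obtained the triple logarithmic rate for Cartan actions. These are the abelian subgroups of $\mathrm{SL}(d,\Z)$ which satisfy (B1) and (B3) and are maximal in rank. Maximality allows one to expand any chosen eigenspace while contracting all the others. Wang singles it out as a major restriction \cite[\S1.2]{W}, and anticipates that it can be removed at the price of weaker estimates.

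We know of no such result in print. The cases left open include all $\Z^2$-actions with real eigenvalues in dimension $d\ge4$, and non-invertible actions as simple as multiplication by $2+i$ and by $3$ on $\C/\Z[i]$. Our first theorem covers every semigroup in Berend's class, with no weakening of the form of the rate.

\begin{thm}\label{th:orbit}
Let $\Sigma$ satisfy {\rm(B1)--(B3)}. There exist effectively computable $c,C,Q_0>0$ with the following property. If $N\ge Q\ge Q_0$ and $x\in\T^d$ satisfies
\begin{equation}\label{eq:dioph}
\dist{qx}\ge 1/N\quad\hbox{for all integers $1\le q<Q$},
\end{equation}
then $\Sigma(N^C)x$ is $(\log\log\log Q)^{-c}$-dense.
\end{thm}

The conclusion implies that infinite invariant sets are dense, so by Berend's theorem none of the hypotheses can be dropped.

\begin{cor}\label{c:orbit}
Let $\Sigma$ satisfy {\rm(B1)--(B3)}. There exist $c,C,Q_0>0$ such that:
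\begin{enumerate}
\item[(i)] if $x$ has finite order $Q\ge Q_0$, then $\Sigma(Q^C)x$ is $(\log\log\log Q)^{-c}$-dense;
\item[(ii)] if $\dist{qx}\ge q^{-k}$ for some $k\ge1$ and all large $q$, then $\Sigma(N)x$ is $(\log\log\log N)^{-c}$-dense for all large $N$;
\item[(iii)] for every $x$ of infinite order, the conclusion of {\rm(ii)} holds for an unbounded set of $N$;
\item[(iv)] for $0<\ve<1/2$, a $\Sigma$-invariant set which is not $\ve$-dense consists of points of order at most $\exp\exp\exp(\ve^{-C})$.
\end{enumerate}
\end{cor}

Theorem \ref{th:orbit} comes from a statement about measures, which need not be invariant. Let $\cD_w$ be the partition of $\T^d$ into half-open cubes of side $2^{-w}$. We write $H_\mu$ for Shannon entropy, and $e(t):=\exp(2\pi\sqrt{-1}\,t)$.

\begin{thm}\label{th:measure}
Let $\Sigma$ satisfy {\rm(B1)--(B3)}. There exist effectively computable $c,C>0$ such that the following holds for $0<\rho\le1$ and all integers $w\ge w_0(\Sigma,\rho)$. If $\mu$ is a probability measure on $\T^d$ with $H_\mu(\cD_w)\ge\rho w$, then there are $\sigma\in\Sigma(2^{Cw})$ and a Borel set $F$ with $\mu(F)\ge c\rho$ such that
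$$
\left|\int_F e(\xi\cdot\sigma y)\,d\mu(y)\right|\le w^{-c\rho}\mu(F)
\quad\hbox{for all $\xi\in\Z^d$ with $0<\|\xi\|\le w^{c\rho}$}.
$$
\end{thm}

When $\mu$ is $\Sigma$-invariant, it dominates the image of $\mu|_F$ under $\sigma$. Hence, if $\limsup_w H_\mu(\cD_w)/w>0$, then $\mu$ dominates a positive multiple of Haar measure. Theorem \ref{th:measure} is thus a quantitative form, for Berend's semigroups, of the measure rigidity theorems of Rudolph \cite{R}, Katok and Spatzier \cite{KS}, and Einsiedler and Lindenstrauss \cite{EL}. Such forms were given in \cite{BLMV} for the circle and in \cite{W} for Cartan actions. In those two cases the earlier papers have a sharper bound for the equidistributed mass, and more explicit constants, than we do.

\begin{cor}\label{c:sets}
Let $\Sigma$ satisfy {\rm(B1)--(B3)}. There exist $c,C>0$ such that for $0<\rho\le 1$:
\begin{enumerate}
\item[(i)] if $w$ is large and $Y\subset\T^d$ meets at least $2^{\rho w}$ cubes of $\cD_w$, then $\sigma Y$ is $w^{-c\rho}$-dense for some $\sigma\in\Sigma(2^{Cw})$;
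\item[(ii)] for all $x$ outside a set of Hausdorff dimension at most $\rho$, the set $\Sigma(N)x$ is $(\log N)^{-c\rho}$-dense for all large $N$.
\end{enumerate}
\end{cor}

For finitely generated $\Sigma$ the rate in (i) is best possible apart from the value of the exponent. Indeed, if $\Sigma$ has $r$ generators, then $\Sigma(2^{Cw})$ has $O(w^r)$ elements, and each of them preserves Haar measure. So the points whose images all avoid a fixed ball, of radius a small multiple of $w^{-r/d}$, form a set of measure at least $1/2$.

We keep the outline of \cite{BLMV} and \cite{W}: two nearby points of an orbit produce a set of positive dimension, and such a set has dense images. The use of elements close to the identity to create arithmetic progressions comes from \cite{B} and \cite{W}, and the second moment estimate follows the method of Host \cite{H}. Two further ingredients take the place of maximal rank. The first is a family of boxes, shaped by the support function of a convex body, for which one group of eigendirections can be enlarged to unit size while the others remain negligible. Inside such a group the measure may concentrate near a subspace, and then some characters do not oscillate on it. The second ingredient confines these characters to a proper rational subspace, which we avoid by an argument with heights. Linear forms in logarithms are not needed.

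In Section \ref{s:prelim} we construct the boxes and the progressions. Section \ref{s:escape} deals with avoiding rational subspaces. In Section \ref{s:entropy} we cut a measure of positive entropy into pieces to which these tools apply, and in Section \ref{s:proof} we prove the results stated above.

\section{Preliminaries}\label{s:prelim}

From now on $\Sigma$ satisfies (B1)--(B3).

\subsection{Eigencoordinates}
Fix $g$ as in (B1). Then $K:=\Q[g]$ is a field of degree $d$, and $\Q^d$ is a one-dimensional vector space over $K$. Every rational matrix commuting with $g$ therefore lies in $K$, and so $\Sigma\subset K^\times$. Fix a basis of $\C^d$ consisting of eigenvectors of $g$. For $z\in\R^d$ we denote by $z_1,\dots,z_d$ its coordinates in this basis, and for $\sigma\in K$ we denote by $\sigma_1,\dots,\sigma_d$ the corresponding eigenvalues. Thus $(\sigma z)_j=\sigma_jz_j$, and $\max_j|z_j|$ is comparable to $\|z\|$.

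Choose $a_1,\dots,a_r\in\Sigma$ so that $a_1,a_2$ are multiplicatively independent and every eigenvector is expanded by at least one $a_k$. For $n\in\Z^r$ put $a^n:=a_1^{n_1}\cdots a_r^{n_r}\in K^\times$. There are vectors $\lambda_1,\dots,\lambda_d\in\R^r$ such that
$$
|(a^n)_j|=2^{\lambda_j\cdot n},
$$
and each $\lambda_j$ has a positive entry. Let $|\cdot|$ be the Euclidean norm on $\R^r$, and let $u_j:=\lambda_j/|\lambda_j|$.

Constants denoted by $c,C,c_1,\dots$, and those implied by $O(\cdot)$, $\ll$ and $\asymp$, depend only on $g,a_1,\dots,a_r$ and can be computed from them. In particular they do not depend on $\rho$. The letters $c$ and $C$ may change value from one statement to another.

\subsection{Weights}
The numbers $t_j$ in the next lemma are the values at $\lambda_j$ of the support function of a cube with rounded corners.

\begin{lem}\label{l:weights}
There exist $t_1,\dots,t_d>0$ and $v_1,\dots,v_d\in[1,\infty)^r$ such that for all $j$ and $k$,
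$$
\lambda_j\cdot v_j=t_j\quad\hbox{and}\quad
\lambda_k\cdot v_j\le t_k-\tfrac12|\lambda_k|\,|u_k-u_j|^2 .
$$
\end{lem}

\begin{proof}
Take $A$ so large that each function $n\mapsto\lambda_j\cdot n$ has a positive maximum on the cube $[2,A]^r$, and let $v_j'$ be a point where this maximum is attained. Put $v_j:=v_j'+u_j$ and $t_j:=\lambda_j\cdot v_j'+|\lambda_j|$. Then $\lambda_j\cdot v_j=t_j$. Since $\lambda_k\cdot v_j'\le\lambda_k\cdot v_k'$, we also have
$$
t_k-\lambda_k\cdot v_j\ge|\lambda_k|(1-u_k\cdot u_j)=\tfrac12|\lambda_k|\,|u_k-u_j|^2. \qedhere
$$
\end{proof}

We write $t_-:=\min_j t_j$ and $t_+:=\max_j t_j$.

\subsection{Approximate progressions}\label{s:prog}
Let $I$ be a sufficiently large integer, and put
$$
L:=I^{4d+8}.
$$
Join two indices $j,k$ by an edge if $|u_j-u_k|\le L^{-2}$, and call the connected components of this graph \emph{classes}. They are approximate versions of the coarse Lyapunov subspaces. Working with them spares us from deciding whether two of the $\lambda_j$ are exactly proportional.

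\begin{lem}\label{l:near}
For every class $V$ there is $p\in\Z^r$ with $|p|\ll L$ such that $\theta:=a^p-1$ satisfies
$$
2^{-O(L)}\le|\theta_k|\le2^{O(L)}\ \hbox{ for all $k$},\qquad
|\theta_k|\ll I^{-4}\ \hbox{ for $k\in V$}.
$$
\end{lem}

\begin{proof}
Fix $j\in V$. To each $n=(n_1,n_2,0,\dots,0)$ with $0\le n_1,n_2\le L$ attach the number $\lambda_j\cdot n=O(L)$ and the arguments of $(a^n)_k$ for $k\in V$. The range of these data is covered by $O(LI^{4(d+1)})=O(L^2I^{-4})$ cubes of side $I^{-4}$. So two distinct vectors $n$ fall in the same cube. Let $p$ be their difference. For $k\in V$ we have $|u_k-u_j|\le dL^{-2}$, whence
$$
|\lambda_k\cdot p|\ll|\lambda_j\cdot p|+L^{-1}\ll I^{-4}.
$$
The argument of $(a^p)_k$ is also $O(I^{-4})$, and therefore $|\theta_k|\ll I^{-4}$.

Write $p=p'-p''$, where $p'$ and $p''$ have non-negative entries of size $O(L)$. By the independence of $a_1$ and $a_2$, the integer matrix $a^{p'}-a^{p''}$ is a non-zero element of $K$. Its eigenvalues have modulus at most $2^{O(L)}$, and their product is a non-zero integer. Hence they have modulus at least $2^{-O(L)}$. Division by $a^{p''}$ gives the same bounds for $\theta$.
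\end{proof}

We fix one such $\theta$ for each class, and put $\beta_k:=|\theta_k|$, where $\theta$ belongs to the class of $k$. Thus $2^{-O(L)}\le\beta_k\le1$. Our boxes are the unit balls of the norms
$$
\|z\|_\ell:=\max_k\,\beta_k2^{t_k\ell}|z_k|,\qquad \ell\in\R.
$$
The following proposition is used in the proofs of both main theorems.

\begin{prop}\label{p:prog}
For every $\ell\ge L^6$ and every index $j$, there exist elements $s_0,\dots,s_{I-1}\in\Sigma(2^{C\ell})$ and a real matrix $D$ such that for all $z\in\R^d$,
\begin{equation}\label{eq:D}
\beta_j2^{t_j\ell}|z_j|\ll\|Dz\|\ll\|z\|_\ell
\end{equation}
and
\begin{equation}\label{eq:prog}
s_iz=s_0z+iDz+O\left(I^{-2}\|z\|_\ell\right)\quad\hbox{for $0\le i<I$}.
\end{equation}
\end{prop}

\begin{proof}
Let $V$ be the class of $j$, let $p$ and $\theta$ be attached to $V$, and put $\tau:=a^p$. Let $n$ be obtained from $\ell v_j$ by rounding its entries down. We set
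$$
s_i:=a^{n+ip}=\tau^ia^n,\qquad D:=\theta a^n.
$$
The entries of $n$ are at least $L^6$, and those of $ip$ are $O(IL)$. So the entries of $n+ip$ are positive and $O(\ell)$, which shows that $s_i\in\Sigma(2^{C\ell})$.

We may assume that $\|z\|_\ell=1$. Put $y:=a^nz$. For $k\in V$, Lemma \ref{l:weights} gives $|(a^n)_k|\ll2^{t_k\ell}$, so that
$$
|(Dz)_k|=|\theta_ky_k|\ll1 .
$$
For $k=j$ it gives $|(Dz)_j|\asymp\beta_j2^{t_j\ell}|z_j|$. Since $I|\theta_k|\le1$, the binomial theorem yields
$$
|\tau_k^iy_k-y_k-i\theta_ky_k|\le i^2|\theta_k|^2|y_k|\ll I^{-2}\quad\hbox{for $k\in V$}.
$$
For $k\notin V$ we have $|u_k-u_j|>L^{-2}$, and Lemma \ref{l:weights} gives
$$
|y_k|\ll\beta_k^{-1}2^{-c\ell L^{-4}}\le2^{O(L)-cL^2}.
$$
The numbers $|\tau_k^i|$ and $|\theta_k|$ are at most $2^{O(IL)}$, and $IL=o(L^2)$. Hence $|(s_iz)_k|$ and $|(Dz)_k|$ are both at most $I^{-3}$. Taken together, these estimates prove \eqref{eq:D} and \eqref{eq:prog}.
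\end{proof}

\section{Escape from rational subspaces}\label{s:escape}

Let $h$ be the transpose of $g$. In this section we show that a small power of $h$ moves all short integer vectors out of a given rational subspace. It is essential that the bound does not depend on the subspace.

\begin{prop}\label{p:escape}
For every $R\ge2$ there is a positive integer $M\ll\log R$ with the following property. For every proper subspace $U\subset\Q^d$, at least half of the integers $m\in[0,M)$ satisfy
\begin{equation}\label{eq:escape}
h^m\xi\notin U\quad\hbox{for all $\xi\in\Z^d$ with $0<\|\xi\|\le R$}.
\end{equation}
\end{prop}

We first record a quantitative consequence of (B1).

\begin{lem}\label{l:height}
Let $W$ be a non-zero proper subspace of $\Q^d$, let $m\in\Z$ and let $X\ge2$. If each of $W$ and $h^mW$ is spanned by integer vectors of norm at most $X$, then $|m|\ll\log X$.
\end{lem}

\begin{proof}
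Let $k=\dim W$. Taking exterior products of bases, we represent $W$ and $h^mW$ by non-zero vectors $\omega,\omega'\in\bigwedge^k\Z^d$ of norm $O(X^k)$. Then $h^m\omega$ is proportional to $\omega'$. Fix a basis of $\bigwedge^k\C^d$ consisting of eigenvectors of $h$ with algebraic entries. Let $\gamma_J$ be the eigenvalues, and let $\omega_J,\omega'_J$ be the coordinates in this basis. These coordinates are algebraic numbers of logarithmic Weil height $O(\log X)$.

Suppose that $\gamma_J/\gamma_{J'}$ is a root of unity whenever $\omega_J\omega_{J'}\ne0$. Then $\omega$ is an eigenvector of some $h^n$ with $n\ge1$. So $h^nW=W$, which contradicts (B1). Hence there are $J,J'$ with $\omega_J\omega_{J'}\neq0$ for which $\gamma:=\gamma_J/\gamma_{J'}$ is not a root of unity. We have
$$
\gamma^m=\frac{\omega'_J\,\omega_{J'}}{\omega'_{J'}\,\omega_J}.
$$
The right-hand side has height $O(\log X)$, and the height of the left-hand side is $|m|$ times that of $\gamma$. The number $\gamma$ belongs to a fixed finite set, and its height is positive by Kronecker's theorem. The lemma follows.
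\end{proof}

\begin{proof}[Proof of Proposition \ref{p:escape}]
Call $m\ge0$ \emph{bad} if \eqref{eq:escape} fails. For each bad $m$ choose $\xi_m\in\Z^d$ with $0<\|\xi_m\|\le R$ and $h^m\xi_m\in U$. For an interval $J$ of non-negative integers, let $W(J)\subset U$ be the span of the vectors $h^m\xi_m$ with $m\in J$ bad.

Put $T_0:=\lceil\log R\rceil$. If $J=[n,n+T)$ with $T\ge T_0$, then $h^{-n}W(J)$ is spanned by integer vectors of norm at most $2^{O(T)}$. Suppose that $J'=[n',n'+T)$ and $W(J)=W(J')\ne0$. Then Lemma \ref{l:height} gives $|n-n'|\ll T$. Consequently, among disjoint intervals of a common length $T\ge T_0$, at most $C_1$ can have the same non-zero space $W(J)$, where $C_1$ is a fixed integer.

Let $B:=2dC_1$. We claim that if $J$ has length $B^kT_0$ and $\dim W(J)\le k$, then the proportion of bad integers in $J$ is at most $k/(2d)$. If $W(J)=0$, and in particular if $k=0$, there are no bad integers in $J$. Otherwise divide $J$ into $B$ intervals $J'$ of equal length. At most $C_1$ of them have $W(J')=W(J)$, and they occupy a proportion at most $1/(2d)$ of $J$. The others have $\dim W(J')\le k-1$, so the claim follows by induction.

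Since $\dim U\le d-1$, we may take $M:=B^{d-1}T_0$.
\end{proof}

\section{Measures of positive entropy}\label{s:entropy}

Throughout this section $\mu$, $\rho$ and $w$ are as in Theorem \ref{th:measure}, and $w$ is sufficiently large in terms of $\rho$. We regard $\mu$ as a measure on $[0,1)^d\subset\R^d$. We use the constructions of Section \ref{s:prog} with
$$
I:=\lfloor w^{1/(28d+56)}\rfloor,\quad\hbox{so that}\quad L^7\le w .
$$
Our aim is to find a scale at which a substantial part of $\mu$ splits into pieces, each of which is spread out with respect to all short characters outside a proper subspace. We begin with the choice of the scale.

\begin{lem}\label{l:scale}
There is a constant $0<c_1\le1/8$ such that the following holds with $\alpha:=c_1\rho$. There exist a number $\ell$ with $L^6\le\ell\ll w$, an index $j$, a finite Borel partition $\cP$ of $[0,1)^d$, and a Borel set $E$ with $\mu(E)\ge\alpha$, such that for every $P\in\cP$:
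\begin{enumerate}
\item[(a)] $\|y-y'\|_\ell\le I^{-\alpha}$ for all $y,y'\in P$;
\item[(b)] $\mu(E\cap P\cap S)\le I^{-\alpha}\mu(P)$ for every Borel set $S\subset\R^d$ such that $DS$ has diameter at most $I^{-1/2}$.
\end{enumerate}
Here $D$ is the matrix attached to $\ell$ and $j$ by Proposition \ref{p:prog}.
\end{lem}

\begin{proof}
For $\ell\ge0$, divide $\C$ into dyadic squares of side $2^{-\lfloor t_j\ell\rfloor}$. Let $\cP^j_\ell$ be the partition of $[0,1)^d$ according to the square containing $\beta_jy_j$, and let $\cP_\ell$ be the common refinement of $\cP^1_\ell,\dots,\cP^d_\ell$. These partitions become finer as $\ell$ increases, and two points in one atom of $\cP_\ell$ satisfy $\|y-y'\|_\ell\le3$.

The partition $\cP_\ell$ has $O(2^{2dt_+\ell})$ atoms. So for $\ell_0:=\rho w/(8dt_+)$,
$$
H_\mu(\cP_{\ell_0})\le\rho w/4+O(1).
$$
For $\ell\ge2w/t_-$, the atoms of $\cP_\ell$ have diameter at most $2^{O(L)-2w}<2^{-w}$. Each of them then meets at most $2^d$ cubes of $\cD_w$, and so
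$$
H_\mu(\cP_\ell)\ge\rho w-d .
$$
Put $b:=(\log I)/(4t_+)$. We pass from $\ell_0$ beyond $2w/t_-$ in $O(w/b)$ steps of length $b$. In one of these steps the entropy grows by $\gg\rho b$. Thus there is $\ell$ with $\ell_0-b\le\ell\ll w$ and
$$
H_\mu(\cP_{\ell+2b}\mid\cP_{\ell+b})\gg\rho\log I .
$$
Note that $\ell\ge w^{6/7}\ge L^6$. Put $\cP:=\cP_{\ell+b}$. By subadditivity of conditional entropy, some index $j$ satisfies
\begin{equation}\label{eq:incr}
H_\mu(\cP^j_{\ell+2b}\mid\cP)\ge4\alpha\log I,
\end{equation}
provided that $c_1$ is small enough. We also require $c_1\le t_-/(8t_+)$. For $y,y'$ in one atom of $\cP$ we then have
$$
\|y-y'\|_\ell\le3\cdot2^{-t_-b}\le 3I^{-2\alpha},
$$
which proves (a).

For $\mu$-almost every $y$, define $f(y):=\log\big(\mu(P)/\mu(P\cap P')\big)$, where $P\in\cP$ and $P'\in\cP^j_{\ell+2b}$ are the atoms containing $y$. The integral of $f$ is the left-hand side of \eqref{eq:incr}. Each $P$ meets at most $4^{t_jb+1}\le I$ atoms $P'$, so $\mu\{f>\log I+t\}\le2^{-t}$ for $t\ge0$. With $E:=\{f\ge2\alpha\log I\}$, we obtain
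$$
4\alpha\log I\le\int f\,d\mu\le2\alpha\log I+\mu(E)\log I+2 .
$$
Hence $\mu(E)\ge\alpha$.

Finally, let $S$ be as in (b). Since $I^{-1/2}=2^{-2t_+b}$, it follows from \eqref{eq:D} that
$$
\beta_j|y_j-y_j'|\ll2^{-t_j(\ell+2b)}\quad\hbox{for $y,y'\in S$}.
$$
So $S$ meets $O(1)$ atoms $P'$. By the definition of $E$, each of them satisfies $\mu(E\cap P\cap P')\le I^{-2\alpha}\mu(P)$. This proves (b).
\end{proof}

We fix the data given by Lemma \ref{l:scale}, and introduce the parameters
$$
R:=I^{c_2\alpha},\qquad\ve:=R^{-d-3},\qquad X:=R\,\|h\|^M,
$$
where $M$ is attached to $R$ by Proposition \ref{p:escape}. Since $X\le R^{O(1)}$, we can choose the constant $c_2>0$ so that
\begin{equation}\label{eq:param}
X^d\le I^{\alpha/2}\quad\hbox{and}\quad\ve^{d+1}\ge I^{-\alpha/2}.
\end{equation}

\begin{prop}\label{p:pieces}
There are disjoint Borel sets $F_1,\dots,F_n$, each contained in an atom of $\cP$, and proper subspaces $U_1,\dots,U_n$ of $\Q^d$, such that $\sum_k\mu(F_k)\ge\alpha/2$ and
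\begin{equation}\label{eq:spread}
\mu\big\{y\in F_k:\ |\eta\cdot Dy-t|\le I^{-3/4}\big\}\le\ve\,\mu(F_k)
\end{equation}
for all $t\in\R$ and all $\eta\in\Z^d\setminus U_k$ with $\|\eta\|\le X$.
\end{prop}

\begin{proof}
By a \emph{slab of order $q$} we mean a set
$$
S=\big\{y\in\R^d:\ |\eta_i\cdot Dy-b_i|\le I^{-3/4}\ \hbox{ for $i=1,\dots,q$}\big\},
$$
where $b_i\in\R$ and $\eta_1,\dots,\eta_q$ are linearly independent integer vectors of norm at most $X$. The slab of order $0$ is $\R^d$. If $S$ has order $d$, then by Cramer's rule and \eqref{eq:param} the diameter of $DS$ is
$$
O(X^{d-1}I^{-3/4})=O(I^{-11/16}).
$$
So Lemma \ref{l:scale}(b) applies to $S$.

Fix $P\in\cP$ with $\mu(P)>0$, and let $E'\subset E\cap P$ be a Borel set with $\mu(E')\ge\ve\mu(P)$. Let $q$ be the largest integer for which some slab $S$ of order $q$ satisfies
$$
\mu(E'\cap S)\ge\ve^{q+1}\mu(P).
$$
It exists because $q=0$ is admissible. We have $q<d$ by Lemma \ref{l:scale}(b), since $\ve^{d+1}>I^{-\alpha}$. Take $E'\cap S$ as one of the sets $F_k$, and let $U_k$ be the span of $\eta_1,\dots,\eta_q$. For $\eta\notin U_k$, the set in \eqref{eq:spread} is the intersection of $E'$ with a slab of order $q+1$. By the maximality of $q$, its measure is less than $\ve^{q+2}\mu(P)\le\ve\mu(F_k)$.

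We start with $E'=E\cap P$, remove the piece just found, and repeat for as long as $\mu(E')\ge\ve\mu(P)$. Each piece has measure at least $\ve^d\mu(P)$, so the process stops. Doing this for every $P$, we obtain pieces of total measure at least $\mu(E)-\ve\ge\alpha/2$.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

We treat measures first, then sets of positive dimension, and finally single orbits.

\begin{proof}[Proof of Theorem \ref{th:measure}]
We keep the notation of Section \ref{s:entropy}. Let $s_0,\dots,s_{I-1}$ be the elements attached to $\ell$ and $j$ by Proposition \ref{p:prog}.

For each $k$, at least half of the integers $m\in[0,M)$ satisfy \eqref{eq:escape} with $U=U_k$. By averaging, we can fix one $m\in[0,M)$ such that the pieces $F_k$ for which \eqref{eq:escape} holds have total measure at least $\alpha/4$. Let $F$ be their union.

Let $F_k$ be one of these pieces, and let $\xi\in\Z^d$ with $0<\|\xi\|\le R$. Then $\eta:=h^m\xi$ lies outside $U_k$ and has norm at most $X$. Since $\xi\cdot g^ms_iy=\eta\cdot s_iy$, we have
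\begin{equation}\label{eq:square}
\frac1I\sum_{i=0}^{I-1}\left|\int_{F_k}e(\xi\cdot g^ms_iy)\,d\mu(y)\right|^2
=\int_{F_k}\int_{F_k}\frac1I\sum_{i=0}^{I-1}e(\eta\cdot s_iz)\,d\mu(y)\,d\mu(y'),
\end{equation}
where $z:=y-y'$. By Lemma \ref{l:scale}(a), $\|z\|_\ell\le I^{-\alpha}$. So \eqref{eq:prog} gives
$$
\eta\cdot s_iz=\eta\cdot s_0z+i\,\eta\cdot Dz+O(XI^{-2}),
$$
while \eqref{eq:D} and \eqref{eq:param} give $|\eta\cdot Dz|\ll XI^{-\alpha}\le I^{-\alpha/2}$. In particular, $|\eta\cdot Dz|\le1/2$.

If $|\eta\cdot Dz|>I^{-3/4}$, then summing the geometric series shows that the integrand on the right of \eqref{eq:square} is
$$
O(I^{-1/4}+XI^{-2})=O(\ve).
$$
By \eqref{eq:spread}, applied with $t=\eta\cdot Dy'$, the remaining pairs $(y,y')$ have measure at most $\ve\mu(F_k)^2$. Hence \eqref{eq:square} is $O(\ve\mu(F_k)^2)$.

We add up the pieces using Minkowski's inequality, and then sum over $\xi$. This gives
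$$
\frac1I\sum_{i=0}^{I-1}\ \sum_{0<\|\xi\|\le R}\left|\int_Fe(\xi\cdot g^ms_iy)\,d\mu(y)\right|^2
\ll R^d\ve\,\mu(F)^2=R^{-3}\mu(F)^2 .
$$
As $R$ is large, there is $i$ such that $\sigma:=g^ms_i$ satisfies
$$
\left|\int_Fe(\xi\cdot\sigma y)\,d\mu(y)\right|\le R^{-1}\mu(F)\quad\hbox{for all $0<\|\xi\|\le R$}.
$$
Since $\ell\ll w$ and $m\ll\log w$, we have $\sigma\in\Sigma(2^{Cw})$. Moreover $R\ge w^{c\rho}$ and $\mu(F)\ge c\rho$ for a suitable $c>0$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sets}]
(i) Choose one point of $Y$ in each cube that it meets, and let $\mu$ be the uniform measure on these points. Then $H_\mu(\cD_w)\ge\rho w$. Let $\sigma$, $F$ and $c$ be given by Theorem \ref{th:measure}, let $\nu$ be the image under $\sigma$ of the normalised restriction of $\mu$ to $F$, and put $T:=\lfloor w^{c\rho}\rfloor$. The Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT} states that for every box $B\subset\T^d$ with sides parallel to the axes,
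$$
|\nu(B)-\operatorname{vol}(B)|\ll\frac1T+\sum_{0<\|\xi\|\le T}\frac{|\widehat\nu(\xi)|}{\pi(\xi)},
$$
where $\pi(\xi)$ is the product of the absolute values of the non-zero entries of $\xi$. Here the right-hand side is $O(T^{-1}(\log T)^d)$. So every cube of side $T^{-1/(2d)}$ has positive $\nu$-measure, and therefore meets $\sigma Y$. This proves (i), with a smaller $c$.

(ii) Let $c,C$ be as in (i), and put $\delta_w:=w^{-c\rho}$. For $y\in\T^d$, consider the set of $x$ such that no point of $\Sigma(2^{Cw})x$ lies within $\delta_w$ of $y$. By (i), this set meets fewer than $2^{\rho w}$ cubes of $\cD_w$. Now let $y$ run through a $\delta_w$-dense set of $O(\delta_w^{-d})$ points. We see that the points $x$ for which $\Sigma(2^{Cw})x$ is not $2\delta_w$-dense are covered by $O(\delta_w^{-d}2^{\rho w})$ cubes of side $2^{-w}$. The series $\sum_w\delta_w^{-d}2^{(\rho-s)w}$ converges for every $s>\rho$. Hence the points for which this happens for infinitely many $w$ form a set of Hausdorff dimension at most $\rho$. It remains to take $w=\lfloor(\log N)/C\rfloor$ and to decrease $c$.
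\end{proof}

To pass to single orbits, we show that two nearby points generate a set to which Corollary \ref{c:sets} applies.

\begin{prop}\label{p:pair}
Let $\delta>0$ be sufficiently small, and let $x',x''\in\T^d$ satisfy $1/N\le\dist{x'-x''}\le\delta$. Then the set $\Sigma(N^C)\{x',x''\}$ is $(\log\log(1/\delta))^{-c}$-dense.
\end{prop}

\begin{proof}
We use Section \ref{s:prog} with $I:=\lfloor(\log(1/\delta))^{1/(28d+56)}\rfloor$, so that $L^7\le\log(1/\delta)$. Let $z\in\R^d$ be a lift of $x'-x''$ with $1/N\le\|z\|\le\delta$. The norm $\|z\|_\ell$ increases continuously with $\ell$, and for $\ell\ge0$ it satisfies
$$
N^{-1}2^{t_-\ell-O(L)}\le\|z\|_\ell\ll\delta\,2^{t_+\ell}.
$$
So there is $\ell$ with $\|z\|_\ell=I^{-3/2}$, and
$$
\log(1/\delta)\ll\ell\ll\log N .
$$
In particular, $\ell\ge L^6$. Let $j$ be an index at which the maximum defining $\|z\|_\ell$ is attained, and apply Proposition \ref{p:prog}. By \eqref{eq:D}, $\|Dz\|\asymp I^{-3/2}$. Hence \eqref{eq:prog} shows that for $i\ne i'$,
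$$
I^{-3/2}\ll\|s_iz-s_{i'}z\|\ll I^{-1/2}.
$$
It follows that $\dist{s_iz-s_{i'}z}>2I^{-2}$.

Put $w:=\lceil2\log I\rceil$. By the last inequality, the pair of cubes of $\cD_w$ containing $s_ix'$ and $s_ix''$ determines $i$. So the set
$$
Y:=\{s_ix',\,s_ix'':\ 0\le i<I\}
$$
meets at least $I^{1/2}\ge2^{w/5}$ cubes. Corollary \ref{c:sets}(i) with $\rho=1/5$ gives $\sigma\in\Sigma(I^{O(1)})$ for which $\sigma Y$ is $w^{-c/5}$-dense. Since $w\asymp\log\log(1/\delta)$ and $\|\sigma s_i\|\le N^{O(1)}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:orbit}]
Let $A:=\lfloor c_3\log Q\rfloor$, with a small constant $c_3>0$, and consider the points $a_1^kx$ for $1\le k\le A$. For $k\ne k'$, the integer matrix $T:=a_1^k-a_1^{k'}$ is a non-zero element of $K$, so it is non-singular. If $c_3$ is small and $Q$ is large, then $a_1^k\in\Sigma(Q)$, we have $1\le|\det T|<Q$, and the adjugate $T^*$ has norm at most $Q$. Since $T^*Tx=(\det T)x$, condition \eqref{eq:dioph} gives
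$$
1/N\le\dist{(\det T)x}\le Q\dist{Tx}.
$$
Thus our $A$ points are at distance at least $N^{-2}$ from each other. By the pigeonhole principle, two of them are at distance at most $\delta:=(\log Q)^{-1/(2d)}$. We apply Proposition \ref{p:pair} to these two points, with $N^2$ in place of $N$. As
$$
\log\log(1/\delta)=\log\log\log Q-O(1),
$$
the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:orbit}]
Let $c,C,Q_0$ be as in Theorem \ref{th:orbit}. We obtain the four statements after decreasing $c$ and increasing $C$.

A point of order $Q$ satisfies \eqref{eq:dioph} with $N=Q$, which gives (i). A point as in (ii) has infinite order, so it satisfies \eqref{eq:dioph} with $N=Q^k$ for all large $Q$. Since $\log\log\log Q^{kC}\sim\log\log\log Q$, this gives (ii).

For (iii), we may assume that the hypothesis of (ii) fails with $k=C+1$. Then for infinitely many $q$ the point $x$ lies within $q^{-C-1}$ of a point $x'$ of order $Q\le q$. These orders tend to infinity, because $x$ has infinite order. For $\sigma\in\Sigma(Q^C)$ we have $\dist{\sigma x-\sigma x'}\le1/Q$, and so (iii) follows from (i).

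Finally, a point whose order is infinite, or at least $Q$, satisfies \eqref{eq:dioph} for all large $N$. Its orbit is therefore $\ve$-dense as soon as $Q\ge Q_0$ and $\log\log\log Q\ge\ve^{-1/c}$. This proves (iv).
\end{proof}

\end{document}
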